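\documentclass[11pt,a4paper]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem*{result}{Result}
\newtheorem*{additivity}{Additivity Theorem}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{ex}[equation]{Example}
\counterwithout{section}{chapter}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\DeclareMathOperator{\ed}{ed}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\cores}{cor}

\begin{document}
\title{A Valuation-Theoretic Approach to the Essential Dimension of Cyclic Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
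\maketitle

\chapter*{Preface}

The description of cyclic field extensions by parameters goes back to Kummer. In the presence of a primitive $n$-th root of unity, every cyclic extension of degree $n$ is given by an equation $x^n=t$, so one parameter is enough. Without roots of unity more parameters are needed. Buhler and Reichstein \cite{BR} made the count precise. The essential dimension $\ed_k(G)$ of a finite group $G$ is the least $d$ such that every $G$-Galois algebra over a field containing $k$ descends to a subfield of transcendence degree at most $d$ over $k$. Its computation is an open problem even for cyclic groups, see the surveys \cite{Me,Re}.

For groups of prime power order much is known. If $A=\prod_j\Z/N_j$ is an abelian $\ell$-group with all $N_j>1$, and $k$ has characteristic different from $\ell$, put
\[ d_k(A)=\sum_j\,[k(\mu_{N_j}):k]. \]
Florence \cite{Fl} proved $\ed_k(A)=d_k(A)$ for cyclic $A$ when $\mu_\ell\subset k$. Karpenko and Merkurjev \cite{KM} extended his theorem to all $\ell$-groups. Together with an upper bound of Ledet \cite{Le}, this gives
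\[ \ed_\Q(\Z/2^a)=2^{a-1},\qquad \ed_\Q(\Z/3^b)=3^{b-1}\qquad(a,b\ge1). \]

The situation changes when the order has several prime factors. Let $n=n_1\cdots n_s$ with $n_i>1$ powers of distinct primes $\ell_i$, and suppose that $k$ contains a primitive $\ell_i$-th root of unity for each $i$. Wong \cite{Wo} proved
\[ \ed_k(\Z/n)\le\sum_{i=1}^s[k(\mu_{n_i}):k]-s+1. \tag{W} \]
Equality is expected. By the work of Brosnan, Reichstein and Vistoli on gerbes \cite{BRV}, it would follow from a conjecture of Colliot-Th\'el\`ene, Karpenko and Merkurjev on the canonical dimension of Severi--Brauer varieties. These authors proved their conjecture for index $6$ in characteristic zero, using the classification of rational surfaces \cite{CKM}. That covers the case where the cyclotomic degrees in (W) are $2$ and $3$. The lower bounds of \cite{Fl,KM}, on the other hand, see one Sylow subgroup at a time. They give the largest of the cyclotomic degrees where their sum is wanted.

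We show here that the contributions of two primes do add up, however large they are.

\begin{result}
Let $a,b\ge1$.
\begin{enumerate}
\item $\ed_\Q(\Z/2^a3^b)=2^{a-1}+3^{b-1}$.
\item Let $p\ne q$ be primes with $p$ odd and $q^{p-1}\not\equiv1\pmod{p^2}$, and let $k=\Q(\mu_{pq})$. Then
\[ \ed_k(\Z/p^aq^b)=p^{a-1}+q^{b-1}-1, \]
so that equality holds in \textup{(W)}.
\end{enumerate}
\end{result}

Theorems \ref{thm:Q} and \ref{thm:cyclo} give the corresponding formulas for all abelian groups of these orders. Both rest on the following lower bound, in which $\rk$ denotes the minimal number of generators.

\begin{additivity}
Let $p\neq q$ be primes, $P$ a finite abelian $p$-group and $Q$ a nontrivial finite abelian $q$-group of exponent $N$. Let $k$ be a field of characteristic zero containing $\mu_q$. Suppose that $k$ has a valuation which is totally ramified in $k(\mu_N)$ and whose residue field $\kappa$ has characteristic $q$. Then there is a purely transcendental extension $\Omega/\kappa$ with
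\[ \ed_k(P\times Q)\ \ge\ d_k(Q)+\ed_\Omega(P)-\varepsilon, \]
where $\varepsilon=0$ if $\mu_p\not\subset\kappa$, and $\varepsilon=\min(\rk P,\rk Q)$ otherwise.
\end{additivity}

The proof constructs a $(P\times Q)$-Galois algebra over a Henselian field and examines the residue field of an arbitrary field of definition. As in \cite{Fl,BRV}, a field over which a $\Z/q^b$-extension is defined has to split a Brauer class, the obstruction to the last step of the cyclic tower. We arrange this class in two stages.

The first stage takes place in characteristic $q$. We write down an algebra with purely inseparable residue algebra, together with a valued splitting field $M$. The Residue Criterion (Theorem \ref{thm:residue}) says that every subfield of $M$ which splits the algebra contains certain prescribed elements in its residue field. This is more than a bound on transcendence degrees. The prescribed elements can be treated as constants, and the parameters required by $P$ come on top of them.

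The second stage is the Lift Theorem (Theorem \ref{thm:lift}). It realizes an unramified lift of this algebra as an obstruction over a field containing $k$. For this we enlarge $k$ so that the cyclotomic tower adjoins $q$-th roots of given elements to the residue field.

Some of these ideas have predecessors. The rigidity of zeros of purely inseparable equations was exploited by Totaro for quasilinear quadrics \cite{To}. Valuations of mixed characteristic were used to obtain results in characteristic zero by Chapman and Tignol \cite{CT} and, for essential dimension, by Farb, Kisin and Wolfson \cite{FKW}. The exchange of a purely inseparable splitting field for a Galois one goes back to Albert and Saltman, see \cite{Sa1}. The isogeny in Lemma \ref{lem:obstr} is the one behind Saltman's generic cyclic extensions \cite{Sa2}.

Only one prime can be the residue characteristic. The method therefore does not settle (W) for three or more primes in general, nor over fields without a suitable valuation.

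\chapter*{Preliminaries and Notation}

\section{Essential dimension}

Let $G$ be a finite abelian group. The $G$-Galois algebras over a field $L$ are classified by $H^1(L,G)$, the group of continuous homomorphisms from the absolute Galois group $G_L$ to $G$. We call its elements characters. For $L\supset k$, the essential dimension of $\tau\in H^1(L,G)$ is the least transcendence degree over $k$ of an intermediate field $L_0$ such that $\tau$ comes from $H^1(L_0,G)$. The maximum over all $L$ and $\tau$ is $\ed_k(G)$. We use the following facts.

\begin{enumerate}
\item[(E1)] For a faithful representation $V$ of $G$ over $k$, the character given by $k(V)/k(V)^G$ has essential dimension $\ed_k(G)$. In particular $\ed_k(G)\le\trdeg(E/k)$ if $k\subset E\subset k(V)$ is a $G$-stable field on which $G$ acts faithfully \cite{BR,BF}.
\item[(E2)] $\ed_k(G\times H)\le\ed_k(G)+\ed_k(H)$, and $\ed_{k'}(G)\le\ed_k(G)$ for every extension $k'/k$ \cite{BR,BF}.
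\item[(E3)] If $A$ is an abelian $\ell$-group and $k$ contains a primitive $\ell$-th root of unity, then $\ed_k(A)=d_k(A)$ \cite{Fl,KM}.
\item[(E4)] $\ed_\Q(\Z/\ell^a)\le\varphi(\ell-1)\,\ell^{a-1}$ for every prime $\ell$, where $\varphi$ is Euler's function \cite{Le}.
\end{enumerate}

\section{Valued fields and cyclic algebras}

Valuations may have any rank. We write $wF$ for the value group and $Fw$ for the residue field of $(F,w)$. A finite extension is unramified if its residue extension is separable of the same degree, and totally ramified if its ramification index equals its degree. A character of a Henselian field is unramified if it is trivial on the inertia group. Such characters correspond bijectively to the characters of the residue field. The following is standard, see \cite{EP} for (V1)--(V4) and \cite{Az} for (V5).

\begin{enumerate}
\item[(V1)] For every extension $K/Fw$ there is a Henselian valued extension of $F$ with value group $wF$ and residue field $K$.
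\item[(V2)] A composite of Henselian valuations is Henselian. A relatively algebraically closed subfield of a Henselian field is Henselian.
\item[(V3)] For an extension $F_0/F$ of valued fields,
\[ \trdeg(F_0/F)\ge\trdeg(F_0w/Fw)+\dim_\Q\bigl((wF_0/wF)\otimes\Q\bigr). \]
\item[(V4)] Let $F$ be Henselian, let $p$ be a prime different from the residue characteristic, and let $\tau$ be a character with values in a cyclic $p$-group. Let $e$ be the order of the image of the inertia group. Then $\mu_e$ is contained in $Fw$ and in $F$, and $\tau=\tau^{\rm ur}+(z)_e$. Here $\tau^{\rm ur}$ is unramified, and $(z)_e$ is the Kummer character of some $z\in F^\times$, composed with an embedding of $\mu_e$. If $e>1$ then $w(z)\notin p\cdot wF$. A Kummer character $(z)_e$ is unramified if and only if $w(z)\in e\cdot wF$.
\item[(V5)] An Azumaya algebra over a Henselian valuation ring is split if its reduction is split.
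\end{enumerate}

For $\chi\in H^1(F,\Z/q)$ and $a\in F^\times$ we write $(\chi,a)$ for the cyclic algebra of degree $q$ and for its Brauer class. If $F$ is Henselian, $\chi$ is unramified and $a$ is a unit, it comes from an Azumaya algebra over the valuation ring with reduction $(\bar\chi,\bar a)$. In characteristic $q$ we write $[c,a)$ when $\chi$ is the Artin--Schreier character of $c$. This algebra has generators $x,z$ with
\[ z^q-z=c,\qquad x^q=a,\qquad xz=(z+1)x. \]
Its class is additive in $c$ and multiplicative in $a$, and $[c^q-c,a)=[a,a)=0$. For these facts and for corestriction see \cite{GS}.

\chapter{Splitting Fields in Characteristic $q$}

This chapter supplies the algebra from which the obstruction will be built. The argument compares dimensions in the residue algebra.

\section{Reduction of split algebras}

\begin{lemma}\label{lem:module}
Let $O$ be a valuation ring with quotient field $E$ and residue field $\bar E$. Let $\Lambda$ be an $O$-algebra which is free of rank $n^2$ as a module. If $\Lambda\otimes E\cong M_n(E)$, then $\Lambda\otimes\bar E$ has a module of dimension $n$ over $\bar E$. In particular, if $\Lambda$ is an Azumaya algebra, then $\Lambda\otimes\bar E$ is split.
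\end{lemma}

\begin{proof}
Choose $0\ne\xi\in E^n$. The $\Lambda$-module $\Lambda\xi$ spans $E^n$. It is finitely generated and torsion free over $O$, hence free of rank $n$. Its reduction is the required module. A central simple algebra of degree $n$ with a module of dimension $n$ is split.
\end{proof}

\section{The Residue Criterion}

Let $I_r=\{0,\dots,q-1\}^r$, and write $a^\nu=a_1^{\nu_1}\cdots a_r^{\nu_r}$ for $\nu\in I_r$. Elements $a_1,\dots,a_r$ of a field $\Omega'$ of characteristic $q$ are called $q$-independent if the $a^\nu$ are linearly independent over $\Omega'^{\,q}$.

\begin{theorem}[Residue Criterion]\label{thm:residue}
Let $a_1,\dots,a_r\in\Omega'$ be $q$-independent, and let $\lambda_i$ $(1\le i\le r)$ and $c_\nu$ $(0\ne\nu\in I_r)$ be nonzero elements of $\Omega'$. In $M=\Omega'(\!(\pi)\!)$ put
\begin{equation}\label{eq:b}
 b_i=\lambda_i^q-\pi^{q-1}\lambda_i+\sum_{\nu\ne0}\nu_i\,c_\nu^q\,a^\nu .
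\end{equation}
Let $M_0\subset M$ be a subfield containing $\pi$ and all $a_i,b_i$, and consider the $M_0$-algebra
\[ D=\bigotimes_{i=1}^r\,[b_i\pi^{-q},a_i). \]
\begin{enumerate}
\item $D$ is split by $M$.
\item If $D$ is split over $M_0$, then the $\pi$-adic residue field $\bar M_0\subset\Omega'$ contains all $\lambda_i$ and all $c_\nu$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Put $g_\nu=(c_\nu/\pi)^qa^\nu$. Then
\[ b_i\pi^{-q}=(\lambda_i/\pi)^q-\lambda_i/\pi+\sum_{\nu\ne0}\nu_ig_\nu. \]
Hence the class of $D$ in $\Br(M)$ is
\[ \sum_{\nu\ne0}\sum_i\nu_i\,[g_\nu,a_i)=\sum_{\nu\ne0}[g_\nu,a^\nu)=\sum_{\nu\ne0}[g_\nu,g_\nu)=0 . \]

(2) Let $x_i,z_i$ be the generators of the $i$-th factor of $D$, and put $y_i=\pi z_i$. Then
\[ x_i^q=a_i,\qquad y_i^q-\pi^{q-1}y_i=b_i,\qquad x_iy_i=(y_i+\pi)x_i . \]
So the monomials $x^\nu y^{\nu'}$ with $\nu,\nu'\in I_r$ form a basis of an order $\Lambda\subset D$ over the valuation ring of $M_0$. Its reduction is the commutative ring
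\[ \bar\Lambda=\bar M_0[x_1,\dots,x_r,y_1,\dots,y_r]/(x_i^q-a_i,\ y_i^q-\bar b_i). \]
This ring is local, with residue field $R=\bar M_0(a_i^{1/q},\bar b_i^{1/q}:1\le i\le r)$. By Lemma \ref{lem:module} it has a module of dimension $q^r$. Every composition factor of that module is isomorphic to $R$, so $[R:\bar M_0]\le q^r$.

The $a_i$ are $q$-independent in $\bar M_0$, so their $q$-th roots already generate an extension of degree $q^r$. That extension is therefore $R$. It follows that
\[ \bar b_i=\sum_{\nu\in I_r}h_{i\nu}^q\,a^\nu\qquad\text{with }h_{i\nu}\in\bar M_0 . \]
On the other hand, \eqref{eq:b} gives $\bar b_i=\lambda_i^q+\sum_{\nu\neq0}(\nu_ic_\nu)^qa^\nu$. As the $a_i$ are $q$-independent in $\Omega'$, we get $h_{i0}=\lambda_i$ and $h_{i\nu}=\nu_ic_\nu$ for $\nu\ne0$. Each such $\nu$ has a coordinate prime to $q$, and the assertion follows.
\end{proof}

\chapter{Embedding of Cyclic Extensions}

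We now pass to characteristic zero and show that lifts of the algebras above occur as obstructions to embedding one cyclic extension into another. All fields of characteristic zero in this chapter contain a fixed primitive $q$-th root of unity. We use it to identify $H^2(F,\Z/q)$ with the $q$-torsion of $\Br(F)$.

\section{Obstruction classes}

Let $n\ge q$ be a power of $q$. The sequence $0\to\Z/q\to\Z/n\to\Z/(n/q)\to0$ has a connecting map
\[ \partial_n:H^1(F,\Z/(n/q))\longrightarrow H^2(F,\Z/q). \]
A character $\phi$ lifts to $H^1(F,\Z/n)$ if and only if $\partial_n\phi=0$.

\begin{defn}
A class in $H^2(F,\Z/q)$ is an \emph{$n$-obstruction} if it lies in the image of $\partial_n$, or equivalently if its image in $H^2(F,\Z/n)$ is zero.
\end{defn}

\begin{remark}\label{rem:obstr}
By the second description, the $n$-obstructions form a subgroup, corestriction preserves them, and an $n$-obstruction is also an $nq$-obstruction.
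\end{remark}

\begin{lemma}\label{lem:obstr}
Suppose that $q$ is odd or that $\sqrt{-1}\in F$. Then every class in $H^2(F,\Z/q)$ which is split by $F(\mu_n)$ is an $n$-obstruction.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $n$-th root of unity, $F'=F(\zeta)$ and $g=[F':F]$. We may assume $g>1$. The group $\Gal(F'/F)$ is a cyclic $q$-group. It has a generator $\gamma$ with $\gamma(\zeta)=\zeta^e$ for an integer $e>1$, where $e\equiv1\pmod q$, and $e\equiv1\pmod4$ if $q=2$. These congruences imply that $(e^g-1)/(e^{g/q}-1)$ is divisible by $q$ exactly once. Since $e$ has order $g$ modulo $n$, the exact power of $q$ dividing $e^g-1$ is $n$.

Let $T=R_{F'/F}\mathbb G_m$. The endomorphism $x\mapsto\gamma(x)x^{-e}$ of $T$ is an isogeny of degree $e^g-1$. Its kernel $C$ contains $\zeta\in T(F)$. So the $q$-primary part of $C$ is the constant group $\langle\zeta\rangle\cong\Z/n$. Because $H^1(F,T)=0$, the map
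\[ H^2(F,\Z/n)\subset H^2(F,C)\longrightarrow H^2(F,T)=\Br(F') \]
is injective. The subgroup of order $q$ of $\langle\zeta\rangle$ is $\mu_q\subset\mathbb G_m\subset T$, and the inclusion $\mathbb G_m\subset T$ induces the restriction $\Br(F)\to\Br(F')$. This proves the lemma.
\end{proof}

\section{Extensions with given residue extension}

A totally ramified abelian extension can be made unramified, with any residue extension we like.

\begin{lemma}\label{lem:twist}
Let $(k,v)$ be a valued field with residue field $\kappa$, and let $k'/k$ be a totally ramified finite abelian extension with group $\Delta$. Let $\mathcal K/\kappa$ be any extension and $\rho\in H^1(\mathcal K,\Delta)$. There is a Henselian valued extension $F$ of $k$ with residue field $\mathcal K$ such that the restriction map $G_F\to\Delta$ is the unramified lift of $\rho$.
\end{lemma}

\begin{proof}
By (V1) choose a Henselian $F_*\supset k$ with value group $vk$ and residue field $\mathcal K$. Let $\eta:G_{F_*}\to\Delta$ be the restriction map, and view $\rho$ as an unramified character of $F_*$. Let $F$ and $U$ be the extensions of $F_*$ cut out by $\eta-\rho$ and by $\rho$. Then $[F:F_*]\le|\Delta|$ and $FU=k'U$.

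The extension $FU/F$ is unramified, so the value group of $F$ is that of $k'U$. It contains $vk'$, in which $vk$ has index $|\Delta|$. Hence $F/F_*$ is totally ramified and $F$ has residue field $\mathcal K$. On $G_F$ we have $\eta=\rho$.
\end{proof}

\section{The Lift Theorem}\label{sec:lift}

Let $k$, $\kappa$ and $N$ be as in the Additivity Theorem. The distinct fields among the $k(\mu_n)$ with $q\mid n\mid N$ form a chain
\[ k=k_0\subset k_1\subset\dots\subset k_r=k(\mu_N),\qquad [k_i:k_{i-1}]=q . \]

\begin{theorem}[Lift Theorem]\label{thm:lift}
Let $K/\kappa$ be any extension and $a_1,\dots,a_r\in K^\times$. There are a Henselian valued extension $(F,u)$ of $k$ with residue field $K$ and units $\tilde a_i\in F$ with residues $a_i$ such that the following holds. If $\chi\in H^1(F,\Z/q)$ is unramified, $1\le i\le r$, and $n$ is a power of $q$ with $k_i\subset k(\mu_n)$, then $(\chi,\tilde a_i)$ is an $n$-obstruction.
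\end{theorem}

\begin{proof}
Put $K_0=K$, $K_i=K_{i-1}(\!(s_i)\!)$ and $\Delta_i=\Gal(k_i/k)$. We construct characters $\rho_i\in H^1(K_i,\Delta_i)$ inductively, starting with $\rho_0=0$. Let $E_i/K_i$ denote the extension cut out by $\rho_i$.

The kernel of $\Delta_i\to\Delta_{i-1}$ is isomorphic to $\Z/q$, and $H^2(K_{i-1},\Z/q)=0$ in characteristic $q$. So $\rho_{i-1}$ lifts to some $\rho'\in H^1(K_{i-1},\Delta_i)$. Over $E_{i-1}$ the character $\rho'$ takes values in $\Z/q$, so it is the Artin--Schreier character of some $c\in E_{i-1}$. Let $\rho_i$ be the sum over $K_i$ of $\rho'$ and the Artin--Schreier character of $a_is_i^{-q}$. Then $\rho_i$ lifts $\rho_{i-1}$, and
\[ E_i=E_{i-1}(\!(s_i)\!)(z),\qquad z^q-z=c+a_is_i^{-q}. \]
The $s_i$-adic residue of $s_iz$ is a $q$-th root of $a_i$.

Apply Lemma \ref{lem:twist} to $k_r/k$, $K_r$ and $\rho_r$. We obtain a Henselian field $(F,u_r)$ with residue field $K_r$. Let $\tilde a_i$ be a $u_r$-unit with residue $a_i$. For $0\le i<r$ let $u_i$ be the composite of $u_{i+1}$ with the $s_{i+1}$-adic valuation. It is Henselian with residue field $K_i$. Put $u=u_0$.

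By construction $Fk_i/F$ is unramified for $u_r,\dots,u_i$, and its $u_i$-residue field is $E_i$. Hence the $u_{i-1}$-residue field of $Fk_i$ contains $a_i^{1/q}$. With (V5) this gives the following statement.
\begin{equation}\label{eq:split}
\parbox{0.8\textwidth}{If $F\subset F'\subset Fk_i$ and $\psi\in H^1(F',\Z/q)$ is unramified for $u_{i-1}$, then $(\psi,\tilde a_i)$ is split by $Fk_i$.}
\end{equation}

Now let $\chi,i,n$ be as in the theorem. The character $\chi$ is also unramified for the coarsening $u_{i-1}$ of $u$. So $(\chi,\tilde a_i)$ is split by $Fk_i\subset F(\mu_n)$. If $q$ is odd or $\sqrt{-1}\in F$, Lemma \ref{lem:obstr} finishes the proof.

Suppose that $q=2$ and $\sqrt{-1}\notin F$. Then $k_1=k(\sqrt{-1})$ and $n\ge4$. Put $F'=Fk_1$.

Case 1: $i=1$. The class $(\chi,\tilde a_1)$ is split by $F'$, so it is a quaternion class $(-1,h)=(h,h)$ with $h\in F^\times$. The map $\partial_4$ sends a quadratic character to its cup square. Thus the class is a $4$-obstruction, and hence an $n$-obstruction.

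Case 2: $i\ge2$. Now $F'/F$ is unramified for $u_{i-1}$. On unramified characters, corestriction corresponds to the trace of Artin--Schreier classes in the separable residue extension. The trace is surjective, so $\chi=\cores_{F'/F}\psi$ with $\psi$ unramified for $u_{i-1}$. By \eqref{eq:split} and Lemma \ref{lem:obstr}, $(\psi,\tilde a_i)$ is an $n$-obstruction over $F'$. The projection formula gives $(\chi,\tilde a_i)=\cores_{F'/F}(\psi,\tilde a_i)$, and Remark \ref{rem:obstr} applies.
\end{proof}

\chapter{Essential Dimension of Abelian Groups}

The two preceding chapters are now combined to construct a character with no small field of definition. Exact values follow by comparison with upper bounds.

\section{Proof of the Additivity Theorem}

Write $Q=\prod_{j=1}^m\Z/N_j$ with $m=\rk Q$. In the notation of \S\ref{sec:lift}, define $r_j$ by $k(\mu_{N_j})=k_{r_j}$. Thus $d_k(Q)=\sum_jq^{r_j}$.

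\subsection{The residue fields}
Let $\Omega$ be the rational function field over $\kappa$ in the variables
\[ a_1,\dots,a_r,\qquad \lambda_{ji}\ \ (1\le j\le m,\ 1\le i\le r_j),\qquad c_{j\nu}\ \ (1\le j\le m,\ 0\ne\nu\in I_{r_j}). \]
Let $V$ be a faithful representation of $P$ over $\Omega$, let $\Omega'=\Omega(V)^P$, and let $\bar\tau\in H^1(\Omega',P)$ be given by $\Omega(V)/\Omega'$. By (E1), $\bar\tau$ has essential dimension $\ed_\Omega(P)$ over $\Omega$. Since $\Omega'\subset\Omega(V)$, the $a_i$ are $q$-independent in $\Omega'$, and $\kappa$ is algebraically closed in $\Omega'$.

Put $M=\Omega'(\!(\pi)\!)$. For each $j$ define $b_{j1},\dots,b_{jr_j}\in M$ by \eqref{eq:b}, using $a_1,\dots,a_{r_j}$, the $\lambda_{ji}$ and the $c_{j\nu}$. Let $K\subset M$ be the field generated over $\kappa$ by $\pi$, the $a_i$ and the $b_{ji}$. Over $K$ put
\[ D_j=\bigotimes_{i=1}^{r_j}\,[b_{ji}\pi^{-q},a_i). \]
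The $\pi$-adic valuation on $K$ has value group $\Z$. By (V3) its residue field $\bar K$ satisfies $\trdeg(\bar K/\kappa)\le r+\sum_jr_j$. Counting the variables of $\Omega$, we get
\begin{equation}\label{eq:count}
 \trdeg(\Omega/\kappa)-\trdeg(\bar K/\kappa)\ \ge\ \sum_j(q^{r_j}-1)=d_k(Q)-m .
\end{equation}

\subsection{The character}
Choose $(F,u)$ and $\tilde a_1,\dots,\tilde a_r$ for $K$ by the Lift Theorem. Let $\chi_{ji}$ be the unramified lift of the Artin--Schreier character of $b_{ji}\pi^{-q}$, and put
\[ \alpha_j=\sum_{i=1}^{r_j}(\chi_{ji},\tilde a_i)\in H^2(F,\Z/q). \]
This class comes from an Azumaya algebra over the valuation ring of $u$ with reduction $D_j$. It is an $N_j$-obstruction, so $\alpha_j=\partial_{N_j}\phi_j$ for some $\phi_j\in H^1(F,\Z/(N_j/q))$.

By (V1) choose a Henselian extension $(L,u)$ of $F$ with the same value group and with residue field $M$. By Theorem \ref{thm:residue}(1) and (V5), $L$ splits each $\alpha_j$. So $\phi_j$ lifts to some $\psi_j\in H^1(L,\Z/N_j)$.

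Let $d\in\{0,m\}$ and $L_d=L(\!(t_1)\!)\cdots(\!(t_d)\!)$. This field carries three Henselian valuations, each refining the one before:
\begin{itemize}
\item the valuation $v_t:L_d^\times\to\Z^d$ given by the $t_j$, with residue field $L$;
\item its composite with $u$, again called $u$, with residue field $M$;
\item the composite $w$ of $u$ with the $\pi$-adic valuation, with residue field $\Omega'$.
\end{itemize}
We have $Fw=\bar K$. Also $wL=wF$, because $uL=uF$ and $\pi\in K$.

For $j\le d$ let $\psi_j'$ be the sum of $\psi_j$ and the Kummer character of $t_j$ with values in $\Z/q\subset\Z/N_j$. For $j>d$ let $\psi'_j=\psi_j$. In both cases $\psi_j'$ lifts $\phi_j$. Let $\tau$ be the $w$-unramified lift of $\bar\tau$. We will bound the essential dimension of
\[ \theta=(\tau,\psi_1',\dots,\psi'_m)\in H^1(L_d,P\times Q). \]

\subsection{Fields of definition}
The character $\theta$ is defined over a subfield of transcendence degree at most $\ed_k(P\times Q)$ over $k$. Let $F_0$ be the algebraic closure in $L_d$ of the compositum of this subfield with $F$. Then
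\begin{equation}\label{eq:upper}
 \trdeg(F_0/F)\le\ed_k(P\times Q),
\end{equation}
and $\theta$ comes from some $\theta_0=(\tau_0,\psi_{1,0},\dots,\psi_{m,0})$ over $F_0$. By (V2), $F_0$ is Henselian for all three valuations. We establish three properties of $F_0$.

\smallskip
(a) \emph{The residue field $F_0w$ contains $\Omega$.}
The map $G_{L_d}\to G_{F_0}$ is surjective, so restriction of characters from $F_0$ to $L_d$ is injective. Hence $\psi_{j,0}$ lifts $\phi_j$ over $F_0$, and $F_0$ splits $\alpha_j$. By Lemma \ref{lem:module} the field $M_0=F_0u$, which lies between $K$ and $M$, splits $D_j$. The $\pi$-adic residue field of $M_0$ is $F_0w$. It contains $\kappa$ and the $a_i$, and by Theorem \ref{thm:residue}(2) it contains all $\lambda_{ji}$ and $c_{j\nu}$.

\smallskip
(b) \emph{The group $wF_0/wF$ has rank $d$.}
Since $wF=wL$, this group is isomorphic to $v_t(F_0^\times)\subset\Z^d$. Let $d_0$ be its rank. The residue characteristic of $v_t$ is zero, so the $v_t$-inertia group of $F_0$ is topologically generated by $d_0$ elements. Its image in $Q$ contains the image of the $v_t$-inertia group of $L_d$, which is $(\Z/q)^d$. Hence $d_0=d$.

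\smallskip
(c) \emph{We have $\trdeg(F_0w/\Omega)\ge\ed_\Omega(P)-\delta$, where $\delta=0$ if $d=0$ or $\mu_p\not\subset\kappa$, and $\delta=\rk P$ otherwise.}
Decompose $P$ into $\rk P$ cyclic factors. By (V4), write the $l$-th component of $\tau_0$ as $\tau_l^{\rm ur}+(z_l)_{e_l}$ with respect to $w$. This component is unramified over $L_d$. So $z_l=h_ly_l^{e_l}$ with $y_l\in L_d^\times$ and a $w$-unit $h_l\in L_d$. The $l$-th component of $\bar\tau$ is then $\bar\tau_l^{\rm ur}+(\bar h_l)_{e_l}$. Thus $\bar\tau$ is defined over the field obtained from $F_0w$ by adjoining the $\bar h_l$ with $e_l>1$. This field contains $\Omega$ by (a), so its transcendence degree over $\Omega$ is at least $\ed_\Omega(P)$.

It remains to see that all $e_l$ equal $1$ in the two special cases. If $d=0$, then $wF_0=wL$, so $w(z_l)\in e_l\cdot wF_0$, and (V4) forces $e_l=1$. If $\mu_p\not\subset\kappa$, then $\mu_p\not\subset\Omega'$, and $\mu_{e_l}\subset F_0w$ forces $e_l=1$.

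\smallskip
Combining \eqref{eq:upper}, (V3), (a)--(c) and \eqref{eq:count}, we obtain
\begin{align*}
 \ed_k(P\times Q)&\ge\trdeg(F_0w/\bar K)+d\\
 &=\trdeg(F_0w/\Omega)+\trdeg(\Omega/\kappa)-\trdeg(\bar K/\kappa)+d\\
 &\ge\ed_\Omega(P)-\delta+d_k(Q)-m+d .
\end{align*}
For $d=0$ this is $d_k(Q)+\ed_\Omega(P)-\rk Q$. For $d=m$ it is $d_k(Q)+\ed_\Omega(P)$ if $\mu_p\not\subset\kappa$, and $d_k(Q)+\ed_\Omega(P)-\rk P$ otherwise. The field $\Omega$ does not depend on $d$, so the Additivity Theorem is proved. \qed

\section{Exact values}

\subsection{The rational numbers}

\begin{theorem}\label{thm:Q}
Let $G=\prod_i\Z/2^{a_i}\times\prod_j\Z/3^{b_j}$ be a finite abelian group, with all $a_i,b_j\ge1$. Then
\[ \ed_\Q(G)=\sum_i2^{a_i-1}+\sum_j3^{b_j-1}. \]
\end{theorem}

\begin{proof}
The upper bound follows from (E2) and (E4). Let $Q$ and $P$ be the $2$-part and the $3$-part of $G$. If $Q$ is trivial, the lower bound follows from (E2) and (E3) over $\Q(\mu_3)$.

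Otherwise apply the Additivity Theorem with $q=2$, $p=3$ and the $2$-adic valuation. It is totally ramified in $\Q(\mu_N)$, and $\kappa=\F_2$, so $\varepsilon=0$. We have $d_\Q(Q)=\sum_i2^{a_i-1}$. Since $4$ has order $3^{b-1}$ modulo $3^b$, (E2) and (E3) give
\[ \ed_\Omega(P)\ge\ed_{\Omega(\mu_3)}(P)=d_{\F_4}(P)=\sum_j3^{b_j-1}. \qedhere \]
\end{proof}

\begin{theorem}
For $p\in\{5,7\}$ and $a\ge1$ we have $\ed_\Q(\Z/2^ap)=2^{a-1}+2$.
\end{theorem}

\begin{proof}
The upper bound again follows from (E2) and (E4). For the lower bound it suffices to show $\ed_\Omega(\Z/p)\ge2$ when $\Omega$ is purely transcendental over $\F_2$. Otherwise (E1) and L\"uroth's theorem give an element of order $p$ in ${\rm PGL}_2(\Omega)$. The ratio $\zeta$ of its eigenvalues is a primitive $p$-th root of unity with $\zeta+\zeta^{-1}\in\Omega$. Then $\zeta+\zeta^{-1}\in\F_2$, so $\zeta\in\F_4$. This is impossible for $p>3$.
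\end{proof}

\subsection{Fields containing the $pq$-th roots of unity}

\begin{theorem}\label{thm:cyclo}
In the situation of the Additivity Theorem, suppose that $\mu_p\subset k$ and $d_\kappa(P)=d_k(P)$. Then
\[ \ed_k(P\times Q)=d_k(P)+d_k(Q)-\min(\rk P,\rk Q). \]
\end{theorem}

\begin{proof}
By (E3), $\ed_\Omega(P)=d_\Omega(P)=d_\kappa(P)=d_k(P)$. So the Additivity Theorem gives the lower bound.

For the upper bound, let $\Z/n$ and $\Z/n'$ be cyclic factors of $P$ and $Q$. Their product acts on the $k$-space $W=k(\mu_n)\oplus k(\mu_{n'})$ by multiplication with roots of unity. As $n$ and $n'$ are coprime, only the identity acts as a scalar. So the action on the function field of $\mathbb P(W)$ is faithful, and (E1) gives $\ed_k(\Z/n\times\Z/n')\le\dim W-1$. Form $\min(\rk P,\rk Q)$ such pairs, and apply (E2) and (E3).
\end{proof}

\begin{cor}\label{cor:cyclo}
Let $p\ne q$ be primes with $p$ odd and $q^{p-1}\not\equiv1\pmod{p^2}$. Then the formula of Theorem \ref{thm:cyclo} holds over $k=\Q(\mu_{pq})$ for every finite abelian $p$-group $P$ and every finite abelian $q$-group $Q$. In particular $\ed_k(\Z/p^aq^b)=p^{a-1}+q^{b-1}-1$ for $a,b\ge1$.
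\end{cor}

\begin{proof}
For trivial $Q$ this is (E3). Otherwise take a place of $k$ above $q$. It is totally ramified in $k(\mu_N)$ for every power $N$ of $q$. Its residue field is $\kappa=\F_{q^f}$, where $f$ is the order of $q$ modulo $p$. Since $f$ divides $p-1$, the hypothesis shows that $p$ divides $q^f-1$ exactly once. As $p$ is odd,
\[ [\kappa(\mu_{p^a}):\kappa]=p^{a-1}=[k(\mu_{p^a}):k]\qquad\text{for all }a\ge1 . \]
Thus $d_\kappa(P)=d_k(P)$.
\end{proof}

\begin{ex}
We have $\ed_\Q(\Z/72)=4+3=7$, while its Sylow subgroups have essential dimensions $4$ and $3$. Since $3^4\not\equiv1\pmod{25}$, we also have $\ed_{\Q(\mu_{15})}(\Z/225)=3+5-1=7$.
\end{ex}

\begin{remark}
If $p$ and $q$ are both odd, their roles in Corollary \ref{cor:cyclo} may be exchanged. The only pairs of odd primes not covered are then the double Wieferich pairs, for which both $q^{p-1}\equiv1\pmod{p^2}$ and $p^{q-1}\equiv1\pmod{q^2}$.
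\end{remark}

\end{document}
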